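# Asymptotic efficiency in nonparametric estimation: a general transfer theorem, with application to ergodic diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a nonparametric counterpart of Le Cam's efficiency theorem. If the Hellinger and Kullback divergences of a model are locally quadratic, and a preliminary estimator has the right rate, then the minimax $L_q$-risk over a convex class is that of the tangent Gaussian model, constant included. The data may be dependent, the model may be nonlinear, and asymptotic equivalence may fail. As applications we treat the drift of a multidimensional diffusion for every positive smoothness, and we find Pinsker's constant for a diffusivity observed at low frequency.

## 1 Introduction

Suppose that one observes a solution of
$$dy_t=S(y_t)\,dt+dw_t,\qquad 0\le t\le T,\tag{1.1}$$
with unknown drift $S$. An estimator is asymptotically efficient if its maximal risk is equivalent to the minimax risk as $T\to\infty$. For scalar ergodic processes, Sobolev balls and the global quadratic risk, Galtchouk and Pergamenshchikov [9] proved the efficiency of an adaptive sequential procedure. Their constant is the one found by Pinsker [21] for Gaussian white noise, with a noise level given by the Fisher information. Our subject is the general law behind this agreement.

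Such results have mostly been obtained one model at a time. Weighted local risks in (1.1) were treated in [7] and [6], and the multivariate quadratic risk in [23]. Golubev [11] derived lower bounds for quadratic risks from local asymptotic normality. The matching upper bounds use linear filters. They therefore need an ellipsoid, the quadratic loss, and a reduction of the given model to a regression.

The other known route is asymptotic equivalence in Le Cam's sense [3], [19]. It covers all bounded losses, but it fails at low smoothness [4] and is hard to establish for dependent data. For (1.1) in dimension $d\ge2$, Dalalyan and Reiß [8] obtained it for gradient drifts of smoothness above $(d-1+\sqrt{2(d-1)^2-1})/2$. For diffusions sampled with a fixed step, the scalar minimax rates are in [10], and multidimensional stability estimates and convergence rates are in [18], [1]. We know of no exact constant for these sampled models.

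We show that exact constants need much less than equivalence. It is enough that the divergences between *two* parameter values agree with a Hilbert norm up to a small *relative* error. The loss levels attainable in the model and in the Gaussian shift are then the same, up to an arbitrarily small fraction of extra data. The upper and lower bounds both follow from this statement.

The proof combines ideas that come from elsewhere. Lindeberg's replacement method for smoothed maxima is used in [5], and Gaussian comparisons of free energies and posteriors appear in [12], [24]. Borell's inequality [2] is used to amplify small probabilities in [14], [17]. Estimation of $L_q$-norms by trigonometric approximation comes from [13], and localization by a preliminary estimator is Le Cam's device.

Section 2 states the results, and Section 3 proves the transfer theorem. The upper and lower bounds are derived in Sections 4 and 5. Auxiliary results, and the verification of the conditions for diffusions, are in the Appendix.

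## 2 Main results

Write $H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$ and $J(P,Q)=KL(P,Q)+KL(Q,P)$. One always has $4H^2\le J$. Decision rules may be randomized. The letters $c,C$ denote positive constants.

For $\theta$ in a separable Hilbert space, $\mathcal G(t)$ is the experiment of observing $\theta+t^{-1/2}Z$, where $Z$ is white noise. We use two standard facts. First, $\mathcal G(t+t')$ is equivalent to an independent pair $\mathcal G(t),\mathcal G(t')$. Second, a shift with a smaller quadratic form $t\|\cdot\|^2$ can be simulated from one with a larger form.

### 2.1 The transfer theorem

Let $\Theta_n$ be a subset of a separable Hilbert space, which may depend on $n$. In the experiment $\mathcal E_n$ one observes $X_0,\dots,X_n$ with values in Polish spaces. The law of $X_0$ does not depend on $\theta$, and $P_{\theta,k}$ is the conditional law of $X_k$ given the past. Let $A_n$ be a finite set of actions, let $\ell:\Theta_n\times A_n\to\mathbb R$ be a loss, and fix $\eta>0$.

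**H₁)** $\operatorname{diam}\Theta_n\le\varphi_n\to0$ and $D_n=n\varphi_n^2\to\infty$. There are $\delta_n\to0$ such that, for all $k,\theta,\theta'$ and every past,
$$\|\theta-\theta'\|^2-\delta_n\varphi_n^2\le4H^2(P_{\theta,k},P_{\theta',k})\le J(P_{\theta,k},P_{\theta',k})\le\|\theta-\theta'\|^2+\delta_n\varphi_n^2 .$$

**H₂)** $\ln|A_n|=O(D_n)$. For every $\varepsilon>0$ there is $c>0$ such that, for large $n$ and each $a\in A_n$, some statistic $\hat\ell_a$ in $\mathcal G(\varepsilon n)$ satisfies
$$\sup_{\theta\in\Theta_n}\mathbf P_\theta\big(|\hat\ell_a-\ell(\theta,a)|>\eta\big)\le e^{-cD_n}.$$

Note that H₂) concerns only the Gaussian experiment.

**Theorem 2.1.** *Assume H₁) and H₂), and let $\varepsilon,\alpha\in(0,1)$. There is $b>0$ such that the following holds for all large $n$ and every function $R:\Theta_n\to\mathbb R$.*

*(i) If a rule in $\mathcal G((1-\varepsilon)n)$ has $\mathbf P_\theta(\ell\le R(\theta))\ge\alpha$ for all $\theta$, then some rule in $\mathcal E_n$ has, for all $\theta$,*
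$$\mathbf P_\theta(\ell>R(\theta)+2\eta\mid X_0)\le e^{-bD_n}\quad a.s.$$

*(ii) If a rule in $\mathcal E_n$ has $\mathbf P_\theta(\ell\le R(\theta))\ge\alpha$ for all $\theta$, then some rule in $\mathcal G((1+\varepsilon)n)$ has, for all $\theta$,*
$$\mathbf P_\theta(\ell>R(\theta)+2\eta)\le e^{-bD_n}.$$

**Remark 2.1.** Condition H₁) does not imply asymptotic equivalence. Let $\Theta_n=\{\varphi_ne_j/\sqrt2:\ j\le m_n\}$ with orthonormal $e_j$. Add to each Gaussian step a coordinate with mean $(-1)^j\sqrt{\delta_n}\varphi_n/2$, where $\delta_nD_n\to\infty$. The parity of $j$ is then estimated consistently. In $\mathcal G(2n)$ this is impossible if $m_n$ grows fast enough. So the second part of H₂) cannot be dropped.

The upper bound on $J$ cannot be replaced by a bound on $H^2$ either. Revealing $\theta$ with probability $\delta_n\varphi_n^2$ at each step changes $H^2$ only by $O(\delta_n\varphi_n^2)$, but it identifies $\theta$ with probability tending to one.

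### 2.2 Asymptotic efficiency

Let $K=[0,1]^d$, and let $|\cdot|_q$ be the norm of $L_q(K;\mathbb R^m)$. Fix finite exponents $q\ge1$ and $u\ge2$ with either $u>q$ or $u=q=2$. A process is observed up to time $T$. Its law depends on $\theta$ in a convex set $\Theta\subset L_u$, and its initial law does not. The risk is
$$\mathcal R(\hat\theta,\theta)=\mathbf E_\theta|\hat\theta-\theta|_q^q .$$

On the span of $\Theta$ we are given Hilbert norms $\|\cdot\|_\theta$, the Fisher norms. They are uniformly equivalent to one separable Hilbert norm $\|\cdot\|$, and $\|h\|_\theta/\|h\|_\vartheta\to1$ uniformly as $\|\theta-\vartheta\|\to0$. Let $\varphi_T,\psi_T\to0$ be rates with $D_T=T\varphi_T^2\to\infty$, and put
$$[h]=\|h\|/\varphi_T+|h|_u/\psi_T .$$

**A₁)** For each $M$ there are $\tau=\tau_T$ with $\tau\varphi_T^2\to0$, and stopping times $0=\sigma_0<\sigma_1<\dots$ with $\sigma_k\ge k\tau$ and $\mathbf E_\theta\sigma_k\le(1+o(1))k\tau$ uniformly. For the conditional laws under $\theta,\theta'$ of the path between $\sigma_{k-1}$ and $\sigma_k$, both $4H^2$ and $J$ equal
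$$\tau\big(\|\theta-\theta'\|_\vartheta^2+o(\varphi_T^2)\big).$$
This holds uniformly in $k$, in the past, and in $\vartheta,\theta,\theta'\in\Theta$ with $[\theta-\vartheta],[\theta'-\vartheta]\le M$.

**A₂)** For each $M,\eta>0$ there is $C$ with the following property. For large $T$ there are a partition of $K$ into equal cubes, between $D_T$ and $CD_T$ in number, and a linear map $\Pi$ into the functions constant on these cubes, such that
$$|\Pi h|_2/\psi_T\le C\|h\|/\varphi_T\ \text{ for all }h,\qquad |h-\Pi h|_q\le\eta\psi_T\ \text{ if }h\in\Theta-\Theta,\ [h]\le M .$$

**A₃)** For each $\varepsilon>0$ there is an estimator $\theta^*$, based on the data up to time $\varepsilon T$, with $\sup_\theta\mathbf E_\theta[\theta^*-\theta]^{2q}=O(1)$. The same holds in $\mathcal G(\varepsilon T)$ with the norm $\|\cdot\|$.

By an approximate projection we may, and do, assume that $\theta^*$ takes values in a countable subset of $\Theta$.

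Put $\Theta(\vartheta,\delta)=\{\theta\in\Theta:\|\theta-\vartheta\|\le\delta\}$. Let $\rho_T(\vartheta,\delta)$ be the minimax risk over this set in $\mathcal G(T)$ with the norm $\|\cdot\|_\vartheta$.

**Theorem 2.2.** *Under A₁)–A₃) there is an estimator $\hat\theta_*$ such that, for every $\delta>0$,*
$$\limsup_{T\to\infty}\ \sup_{\theta\in\Theta}\ \psi_T^{-q}\big(\mathcal R(\hat\theta_*,\theta)-\rho_T(\theta,\delta)\big)\le0 .\tag{2.1}$$

This bound cannot be improved near any point.

**Theorem 2.3.** *Under A₁)–A₃),*
$$\liminf_{\delta\to0}\ \liminf_{T\to\infty}\ \inf_{\vartheta\in\Theta}\ \psi_T^{-q}\Big(\inf_{\hat\theta}\sup_{\theta\in\Theta(\vartheta,\delta)}\mathcal R(\hat\theta,\theta)-\rho_T(\vartheta,\delta)\Big)\ge0 .$$

In particular, the global minimax risk is $\sup_\vartheta\rho_T(\vartheta,\delta)+o(\psi_T^q)$ as $T\to\infty$ and then $\delta\to0$.

### 2.3 Diffusion models

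Let $\theta_k$, $k\in\mathbb Z^d$, be the Fourier coefficients of $\theta$ on $K$. For a compact convex set $O\subset\mathbb R^m$ with nonempty interior, put
$$|\theta|_{(s)}^2=\sum_k(2\pi|k|)^{2s}|\theta_k|^2,\qquad W^s_r=\{\theta:\ |\theta|^2_{(s)}\le r,\ \theta(x)\in O\}.$$
We call $\vartheta\in W_r^s$ *interior* if $|\vartheta|^2_{(s)}<r$ and its values stay away from $\partial O$.

**Model I (continuous observation).** One observes (1.1) in $\mathbb R^d$, with $y_0$ fixed and $S=S_0+\theta\mathbf 1_K$. The known function $S_0$ is Lipschitz and satisfies $\langle S_0(x),x\rangle\le C-c|x|^2$. The class $\Theta$ is any convex set of vector fields with $|\theta|\le L$ that is bounded in the Besov space $B^s_{u,\infty}(K)$, where $s>0$. For $W^s_r$ we take $O=\{|x|\le L\}$. With $\mu_\theta$ the invariant density, set
$$\|h\|=|h|_2,\qquad\|h\|_\theta^2=\int_K|h|^2\mu_\theta,\qquad\varphi_T=\psi_T=T^{-s/(2s+d)} .$$

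**Model II (low frequency).** One observes $y_0,y_1,\dots,y_T$, where $y_0$ is fixed and
$$dy_t=\nabla\theta(y_t)\,dt+\sqrt{2\theta(y_t)}\,dw_t$$
on the torus $\mathbb R^d/\mathbb Z^d$. Here $\Theta=W^s_r$ with $O\subset(0,\infty)$ and $s>d/2+3$. Let $p_\theta(x,y)$ be the one-step transition density, and let $\dot p_\theta h$ be its derivative in the direction $h$. Set
$$\|h\|=\|h\|_{H^{-1}},\qquad\|h\|_\theta^2=\iint\frac{(\dot p_\theta h)^2}{p_\theta},\qquad\varphi_T=T^{-\frac{s+1}{2s+d+2}},\qquad\psi_T=T^{-\frac{s}{2s+d+2}}.$$

**Theorem 2.4.** *Models I and II satisfy the assumptions of Theorems 2.2 and 2.3. In Model I with $q=2$, given countably many classes with a common $L$, one estimator satisfies (2.1) for all of them.*

For ellipsoids the constants are explicit. Let $d\omega$ be the surface measure on the unit sphere $\mathbb S^{d-1}$, which is the counting measure if $d=1$. In Model I put
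$$d'=d,\qquad\Lambda(\theta)=|\mathbb S^{d-1}|\int_K\frac{dx}{\mu_\theta(x)} .$$
In Model II put $d'=d+2$ and
$$\Lambda(\theta)=\frac{2\pi^2}{d+2}\int_K\int_{\mathbb S^{d-1}}\frac{\theta(x)^2\,d\omega\,dx}{\omega^\top I_\theta(x)\,\omega},\qquad I_\theta(x)=\int_K\frac{\nabla_xp_\theta\,\nabla_xp_\theta^\top}{p_\theta}\,dy .$$
In both cases define
$$\gamma(r,\theta)=\Big(\frac{(2s+d')\,r}{d'(2\pi)^{2s}}\Big)^{\frac{d'}{2s+d'}}\Big(\frac{s\Lambda(\theta)}{s+d'}\Big)^{\frac{2s}{2s+d'}} .$$

**Theorem 2.5.** *Let $\Theta=W^s_r$ and $q=2$. In both models,*
$$\lim_{T\to\infty}T^{\frac{2s}{2s+d'}}\inf_{\hat\theta}\sup_{\theta\in\Theta}\frac{\mathcal R(\hat\theta,\theta)}{\gamma(r,\theta)}=1 .$$
*At every interior $\vartheta$, the minimax risk over $\Theta(\vartheta,\delta)$ is $\big(\gamma(r-|\vartheta|_{(s)}^2,\vartheta)+o(1)\big)T^{-2s/(2s+d')}$ as $T\to\infty$ and then $\delta\to0$. The estimator $\hat\theta_*$ attains all these constants.*

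For Model I with $d=1$ this is the constant of [9].

**Remark 2.2.** The estimator $\hat\theta_*$ comes from a minimax theorem, and we make no claim about computing it. Outside the ellipsoidal quadratic case, the results identify the risk with the Gaussian one but give no closed formula. Pointwise and uniform losses are not covered.

## 3 Transfer procedure

In this section we prove Theorem 2.1. We write $\varphi,D,A$ for $\varphi_n,D_n,A_n$. Fix $\theta_0\in\Theta_n$, and let $\mathbf E_0$ be the expectation under $\theta_0$. We regard $\mathcal G=\mathcal G(n)$ as $n$ independent steps $\mathcal G(1)$. These steps also satisfy H₁), with $\varphi^2$ in place of $\delta_n$.

### 3.1 Truncation

Consider one step of either experiment, with the past fixed and conditional laws $P_\theta$. These laws are equivalent, since $J<\infty$. For $0<\kappa\le1/4$ put
$$z_\theta=\frac{dP_\theta}{dP_{\theta_0}}-1,\qquad\xi_\theta=z_\theta\mathbf 1_{\{|z_\theta|\le\kappa\}}-\mathbf E_0z_\theta\mathbf 1_{\{|z_\theta|\le\kappa\}},\qquad\tilde P_\theta=(1+\xi_\theta)P_{\theta_0}.$$
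The following lemma is proved in Appendix A.1.

**Lemma 3.1.** *For fixed $\kappa$ and large $n$, uniformly in the step, the past and $\theta,\theta'$,*
$$|\xi_\theta|\le2\kappa,\qquad\mathbf E_0|z_\theta-\xi_\theta|=o(\varphi^2),\qquad KL(P_\theta,\tilde P_\theta)=o(\varphi^2),$$
$$|\mathbf E_0\xi_\theta\xi_{\theta'}-\langle\theta-\theta_0,\theta'-\theta_0\rangle|\le2\kappa\varphi^2 .$$
*For a Gaussian step, moreover, $\int(d\tilde P_\theta)^2/dP_\theta=1+o(\varphi^2)$.*

Truncating every step gives experiments $\tilde{\mathcal E}_n$ and $\tilde{\mathcal G}$, with unchanged laws under $\theta_0$. Denote the laws in $\mathcal E_n,\tilde{\mathcal E}_n,\mathcal G,\tilde{\mathcal G}$ by $\mathbf P_\theta,\tilde{\mathbf P}_\theta,\mathbf Q_\theta,\tilde{\mathbf Q}_\theta$. The chain rule and the Cauchy–Schwarz inequality give, uniformly in $\theta$ and in the event $B$,
$$KL(\mathbf P_\theta,\tilde{\mathbf P}_\theta)=o(D),\qquad\tilde{\mathbf Q}_\theta(B)\le e^{o(D)}\mathbf Q_\theta(B)^{1/2}.\tag{3.1}$$

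### 3.2 Comparison on the exponential scale

Let $\Theta'\subset\Theta_n$ be finite, and let $w\ge0$ be a function on $\Theta'\times A$. For an experiment with likelihood ratios $L_\theta$ with respect to $\theta_0$, set
$$V^+=\mathbf E_0\max_a\sum_\theta w(\theta,a)L_\theta,\qquad V^-=\mathbf E_0\min_a\sum_\theta w(\theta,a)L_\theta .$$
These are the largest and the smallest values of $\sum_\theta\mathbf E_\theta w(\theta,\hat a)$ over all rules $\hat a$.

**Proposition 3.2.** *For each $b>0$ there is $\kappa$ such that, for large $n$, for all $\Theta'$ and $w$, and conditionally on any value of $X_0$,*
$$V^+(\mathcal G)\ge e^{-bD}V^+(\tilde{\mathcal E}_n),\qquad V^-(\mathcal E_n)\le e^{bD}V^-(\tilde{\mathcal G}).$$

**Proof.** By continuity we may assume $w>0$. For $|\nu|\ge2$ and $x\in(0,\infty)^{\Theta'}$ put
$$x(a)=\sum_\theta w(\theta,a)x_\theta,\qquad\Phi(x)=\Big(\sum_ax(a)^\nu\Big)^{1/\nu}.$$
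Up to a factor of at most $|A|^{1/|\nu|}$, $\Phi(x)$ equals $\max_ax(a)$ if $\nu>0$ and $\min_ax(a)$ if $\nu<0$.

Fix $x$. The numbers $m_a=(x(a)/\Phi(x))^\nu$ sum to one. For any family $(z_\theta)$, let $z^a$ be its convex combination with weights $w(\theta,a)x_\theta/x(a)$. With products taken coordinatewise,
$$\Phi(x(1+z))=\Phi(x)\,\mathcal M\big((z^a)_a\big),\qquad\mathcal M(y)=\Big(\sum_am_a(1+y_a)^\nu\Big)^{1/\nu}.$$
On the cube $\max_a|y_a|\le1/2$ we have $0\le\partial_a\mathcal M\le C_\nu m_a$ and
$$\Big|\mathcal M(y)-1-\sum_am_ay_a-\frac{\nu-1}4\sum_{a,a'}m_am_{a'}(y_a-y_{a'})^2\Big|\le C_\nu\sum_am_a|y_a|^3 .$$
To see this, expand the inner and the outer power, and bound products of moments by Hölder's inequality. The constant $C_\nu$ depends only on $\nu$.

By Lemma 3.1, a truncated step of either experiment therefore satisfies
$$\frac{\mathbf E_0\Phi(x(1+\xi))}{\Phi(x)}=1+\frac{\nu-1}4\sum_{a,a'}m_am_{a'}\|\theta^a-\theta^{a'}\|^2+O_\nu(\kappa\varphi^2).\tag{3.2}$$
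Here $\theta^a$ is the corresponding convex combination of the points $\theta$. The double sum is at most $\varphi^2$ and is the same for both experiments.

The function $\mathcal M$ is convex for $\nu>0$ and concave for $\nu<0$. Its tangent plane at $(\xi^a)_a$, together with Lemma 3.1, gives for large $n$
$$\operatorname{sign}(\nu)\,\mathbf E_0\big[\Phi(x(1+z))-\Phi(x(1+\xi))\big]\ge-C_\nu\kappa\varphi^2\,\Phi(x).\tag{3.3}$$

Let $\nu>0$. Let $L^{(k)}$ be the likelihood vector of the first $k$ steps of $\tilde{\mathcal E}_n$, followed by $n-k$ independent Gaussian steps. The vectors $L^{(k-1)}$ and $L^{(k)}$ differ only in step $k$. Condition on all other steps, and let $x$ be the product of their likelihood ratios. By (3.2) and (3.3),
$$\mathbf E_0\Phi(L^{(k-1)})\ge e^{-C_\nu\kappa\varphi^2}\,\mathbf E_0\Phi(L^{(k)}).$$
For $\nu<0$, use instead $k$ steps of $\mathcal E_n$ followed by $n-k$ steps of $\tilde{\mathcal G}$. The same displayed inequality results.

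Multiplying over $k$ gives both assertions, with $bD$ replaced by $C_\nu\kappa D+|\nu|^{-1}\ln|A|$. It remains to choose $|\nu|$ large and then $\kappa$ small. ∎

### 3.3 Amplification in the Gaussian model

The factor $e^{bD}$ is harmless because of the following threshold property.

**Proposition 3.3.** *Under H₂), for each $\varepsilon\in(0,1)$ there is $b>0$ with the following property for large $n$ and $0<t\le n$. If a rule in $\mathcal G(t)$ has $\mathbf P_\theta(\ell\le R(\theta))\ge e^{-bD}$ for all $\theta$, then some rule in $\mathcal G(t+\varepsilon n)$ has $\mathbf P_\theta(\ell>R(\theta)+2\eta)\le4e^{-bD}$ for all $\theta$.*

**Proof.** Split the data into $Y=\theta+t_1^{-1/2}Z$, where $t_1=t+\varepsilon n/2$, and an independent part $\mathcal G(\varepsilon n/2)$. Let $c$ be the constant of H₂) for the second part. Put $\lambda=\varepsilon/5$ and $b=c\lambda/6$.

Adding fresh noise to $Y$ produces
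$$\theta+t^{-1/2}\big(\varrho Z+\sqrt{1-\varrho^2}\,Z'\big),\qquad\varrho^2=\frac t{t_1}\le\frac{1-\lambda}{1+\lambda}.$$
Do this independently $\lceil e^{3bD/\lambda}\rceil$ times, and apply the given rule to each copy. From the resulting list, choose the action with the smallest $\hat\ell_a$, computed on the second part.

Fix $\theta$. Let $F(z)\in[0,1]$ be the probability that the given rule has $\ell\le R(\theta)$ at the observation $\theta+t^{-1/2}z$. Given $Z$, each entry of the list succeeds with probability
$$G(Z)=\mathbf E\big(F(\varrho Z+\sqrt{1-\varrho^2}Z')\mid Z\big).$$
Borell's inequality [2] states that $\|G\|_{L_{p'}}\ge\|F\|_{L_p}$ for $F\ge0$, $p'<p<1$ and $\varrho^2\le(1-p)/(1-p')$, in any dimension. Taking $p=\lambda$ and $p'=-\lambda$, we get
$$\mathbf EG^{-\lambda}\le(\mathbf EF^\lambda)^{-1}\le(\mathbf EF)^{-1}\le e^{bD}.$$
So $G\ge e^{-2bD/\lambda}$ outside an event of probability at most $e^{-bD}$. In that case the list contains no successful entry with probability at most $\exp(-e^{bD/\lambda})\le e^{-bD}$.

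The list has at most $2e^{cD/2}$ entries. Hence all their losses are estimated to within $\eta$, except with probability $2e^{-cD/2}\le2e^{-bD}$. ∎

### 3.4 Proof of Theorem 2.1

Take $b$ from Proposition 3.3, and apply Proposition 3.2 with $b/8$. The rules with values in $A$ form a convex weak-\* compact set, since the experiments are dominated. The minimax theorem therefore applies against finitely supported priors.

(ii) Let $B$ be the event that the given rule succeeds for $\theta$. Then
$$\alpha\ln\big(1/\tilde{\mathbf P}_\theta(B)\big)\le KL(\mathbf P_\theta,\tilde{\mathbf P}_\theta)+\ln2=o(D).$$
For a finitely supported prior $\pi$, take $w(\theta,a)=\pi_\theta\mathbf 1_{\{\ell(\theta,a)\le R(\theta)\}}$. Proposition 3.2, averaged over $X_0$, gives $V^+(\mathcal G)\ge e^{-bD}$. By the minimax theorem, one rule in $\mathcal G(n)$ succeeds with probability at least $e^{-bD}$ for all $\theta$. Now apply Proposition 3.3.

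(i) Proposition 3.3 gives a rule in $\mathcal G(n)$ that exceeds $R(\theta)+2\eta$ with probability at most $4e^{-bD}$. By (3.1), this probability is at most $e^{-bD/2+o(D)}$ in $\tilde{\mathcal G}$.

Let $\pi_\theta(X_0)\ge0$ be finitely many functions with $\sum_\theta\mathbf E\pi_\theta(X_0)=1$. Apply Proposition 3.2, given $X_0$, to $w(\theta,a)=\pi_\theta(X_0)\mathbf 1_{\{\ell(\theta,a)>R(\theta)+2\eta\}}$. It yields a rule in $\mathcal E_n$ with
$$\sum_\theta\mathbf E_\theta\,\pi_\theta(X_0)\mathbf 1_{\{\ell>R(\theta)+2\eta\}}\le e^{-bD/4}.$$
By the minimax theorem, one rule serves for all $\pi$. This is assertion (i), with $b/4$ in place of $b$. ∎

## 4 Upper bound

### 4.1 Known smoothness

We write $\psi=\psi_T$. Let $\rho(V,t)$ be the minimax risk over a convex set $V$ in $\mathcal G(t)$. Shrinking $V$ towards one of its points by the factor $\lambda^{-1/2}$ shows that
$$\rho(V,t)\le\lambda^{q/2}\rho(V,\lambda t),\qquad\lambda\ge1 .\tag{4.1}$$
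By A₃), the quantities $\rho_T(\vartheta,\delta)$ and the minimax risk of the model are at most $C\psi^q$.

For $\vartheta\in\Theta$ and $a\in L_q$ put
$$U(\vartheta)=\{\theta\in\Theta:[\theta-\vartheta]\le M\},\qquad\ell(\theta,a)=|a-(\theta-\vartheta)/\psi|_q .$$
The action $a$ stands for the estimate $\vartheta+\psi a$. The next lemma is proved in Appendix A.2.

**Lemma 4.1.** *Assume A₂), and fix $M,\eta>0$. There is a finite set $A\subset L_q$ with $\ln|A|=O(D_T)$ such that, uniformly in $\vartheta$ and $\theta\in U(\vartheta)$:*

*(a) some measurable map $a\mapsto a'\in A$ satisfies $\ell(\theta,a')\le\ell(\theta,a)+4\eta$;*

*(b) for each $\varepsilon>0$ and $a\in A$, the loss $\ell(\theta,a)$ can be estimated to within $3\eta$ in $\mathcal G(\varepsilon T)$ with the norm $\|\cdot\|_\vartheta$, with error probability at most $e^{-cD_T}$ for large $T$.*

Take as observations $n\asymp T/\tau$ consecutive blocks from A₁), and use the norm $\sqrt\tau\|\cdot\|_\vartheta$. Then H₁) holds on every subset of $U(\vartheta)$, with $D_n\asymp D_T$, and H₂) holds with $3\eta$ in place of $\eta$. So Theorem 2.1 transfers loss levels in both directions at the cost $10\eta$. Since it applies to any sequence of centres and subsets, the error probabilities tend to zero uniformly.

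**Proof of Theorem 2.2.** Fix a small $\varepsilon$, and fix $M$ and $\eta$. The estimator $\theta^*$ is a function of the first $k_0=\lceil\varepsilon T/\tau\rceil$ blocks. Let $\vartheta$ be one of its countably many values.

Let $(R_\vartheta\psi)^q$ be the minimax risk over $U(\vartheta)$ in $\mathcal G((1-3\varepsilon)T)$ with the norm $\|\cdot\|_\vartheta$. Clearly $R_\vartheta\le M$. By Markov's inequality, a nearly minimax estimator has $\ell\le R_\vartheta+\eta$ with probability at least some $\alpha(M,\eta)>0$.

Apply Theorem 2.1(i) to the next $n=\lfloor(1-2\varepsilon)T/\tau\rfloor$ blocks. As $X_0$ take the first $k_0$ blocks, with their law under $\vartheta$. This law is equivalent to their law under any $\theta\in U(\vartheta)$. We obtain an estimator $\hat\theta_\vartheta$ such that, for $\theta\in U(\vartheta)$,
$$|\hat\theta_\vartheta-\theta|_q\le(R_\vartheta+11\eta)\psi$$
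with conditional probability $1-o(1)$ given the first $k_0$ blocks.

If $|\hat\theta_\vartheta-\vartheta|_q>2M\psi$, replace $\hat\theta_\vartheta$ by $\vartheta$. This does not increase the loss on $U(\vartheta)$. For all $\theta\in\Theta$ it ensures that
$$|\hat\theta_\vartheta-\theta|_q\le3\psi\max(M,[\theta-\vartheta]).\tag{4.2}$$

Use $\hat\theta=\hat\theta_{\theta^*}$ if $\sigma_{k_0+n}\le T$, and $\hat\theta=\theta^*$ otherwise. The second case has probability $o(1)$, because $\sigma_{k_0+n}-(k_0+n)\tau$ is nonnegative with mean $o(T)$.

For large $T$ and $\theta\in U(\vartheta)$ we have $U(\vartheta)\subset\Theta(\theta,\delta)$, and the norms at $\theta$ and $\vartheta$ agree up to $1+o(1)$. So (4.1) gives $(R_\vartheta\psi)^q\le(1-4\varepsilon)^{-q/2}\rho_T(\theta,\delta)$. On the event $[\theta^*-\theta]>M$ we use (4.2) and A₃). Hence, uniformly in $\theta$,
$$\frac{\mathcal R(\hat\theta,\theta)}{\psi^q}\le\Big(\frac{\rho_T(\theta,\delta)^{1/q}}{\psi\sqrt{1-4\varepsilon}}+11\eta\Big)^q+C_\varepsilon M^{-q}+o(1).$$
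Let $\eta\to0$, then $M\to\infty$, then $\varepsilon\to0$. Since $\rho_T$ is monotone in $\delta$, a diagonal choice gives one estimator for all $\delta$. ∎

### 4.2 Unknown smoothness

We prove the last assertion of Theorem 2.4 by selection on held-out data. Let $f$ and $g$ be two estimators bounded by $L$, and suppose that a further time interval of length $2t+2$ is available.

On the first half of it, build a histogram $\hat\mu$ on a fixed fine grid of $K$, truncated to $[c,C]$. By Appendix A.4, the densities $\mu_\theta$ are equicontinuous. With (A.4) and Chebyshev's inequality, this gives $|\mu_\theta/\hat\mu-1|\le\varepsilon$ on $K$, except with probability $O(1/t)$.

Put $v=(f-g)\mathbf 1_K$ and $\bar f=(f+g)/2$. Over the last $t$ units of time compute
$$Z=\frac1t\int\frac{v}{\hat\mu}(y_s)\cdot\big(dy_s-(S_0+\bar f)(y_s)\,ds\big)=\int_Kv\cdot(\theta-\bar f)\frac{\mu_\theta}{\hat\mu}+|v|_2\,\xi .$$
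By (A.4) and Itô's isometry, $\mathbf E_\theta\xi^2=O(1/t)$. Choose $f$ if $Z>0$, and $g$ otherwise.

Let $e_+\ge e_-$ be the $L_2$-errors of the two candidates. Note that $2\int v\cdot(\theta-\bar f)=|g-\theta|_2^2-|f-\theta|_2^2$. If $\hat\mu$ is accurate and the worse candidate is chosen, then
$$e_+^2-e_-^2\le4\varepsilon e_+^2+4e_+|\xi|\le5\varepsilon e_+^2+4\xi^2/\varepsilon .$$
So the risk of the choice is at most $(1-5\varepsilon)^{-1}$ times the smaller risk, plus $O(1/t)$.

Now compute the estimators of Theorem 2.2 for the first $j$ classes on $[0,(1-\varepsilon)T]$, and project their values onto $\{|x|\le L\}$. Make $j-1$ successive comparisons in the remaining time. Use (4.1) and $1/T=o(\psi_T^2)$, and let $j\to\infty$ and $j\varepsilon\to0$ slowly enough. This gives (2.1) for every class. ∎

## 5 Lower bound

**Proof of Theorem 2.3.** Put $V=\Theta(\vartheta,\delta)$, and let $(R\psi)^q$ be the minimax risk of the model over $V$. Recall that $R\le C$. Fix $\varepsilon,M,\eta$. We construct an estimator over $V$ in $\mathcal G(\lambda T)$ with the norm $\|\cdot\|_\vartheta$, where $\lambda=1+C\varepsilon+o_\delta(1)$.

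A part of the Gaussian data, of size $O(\varepsilon T)$, gives the estimator $\theta^*$ of A₃). Condition on its value. If $U=V\cap U(\theta^*)$ is empty, output $\theta^*$. Otherwise $\|\theta^*-\vartheta\|\le2\delta$ for large $T$. The remaining data then simulate $\mathcal G((1+2\varepsilon)T)$ with the norm $\|\cdot\|_{\theta^*}$.

In the original model, the first $n=\lceil T/\tau\rceil$ blocks contain the path up to time $T$. By Markov's inequality, some estimator based on them has error at most $(R+\eta)\psi$ with probability at least $\alpha(\eta)>0$, for all $\theta\in U$.

Theorem 2.1(ii) and Lemma 4.1 turn it into a Gaussian estimator whose error on $U$ is at most $(R+11\eta)\psi$ with probability $1-o(1)$. Modify this estimator so that (4.2) holds with centre $\theta^*$. Then (4.1) and A₃) give
$$\psi^{-q}\rho_T(\vartheta,\delta)\le\lambda^{q/2}\big((R+11\eta)^q+C_\varepsilon M^{-q}+o(1)\big),$$
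uniformly in $\vartheta$. Let successively $T\to\infty$, $\eta\to0$, $M\to\infty$, $\varepsilon\to0$ and $\delta\to0$. ∎

**Proof of Theorem 2.5.** By (4.1) and the continuity of the norms,
$$\sup_{\theta\in\Theta(\vartheta,\delta)}\rho_T(\theta,\delta)\le(1+o_\delta(1))\,\rho_T(\vartheta,2\delta).$$
The local assertion now follows from Theorems 2.2–2.4 and Lemma A.1.

The same argument bounds the normalized risk of $\hat\theta_*$ near every $\vartheta\in\Theta$ by $\gamma(r,\vartheta)+o(1)$. Since $\Theta$ is compact and $\Lambda$ is continuous and positive, the global upper bound follows. The global lower bound follows from the local one at a constant interior function $\vartheta$. ∎

## A Appendix

### A.1 Proof of Lemma 3.1

The function $g(z)=z\ln(1+z)-4(\sqrt{1+z}-1)^2$ is positive for $z\ne0$. It is equivalent to $z\ln(1+z)$ at both ends of $(-1,\infty)$. By H₁), $\mathbf E_0g(z_\theta)=J-4H^2=o(\varphi^2)$. Therefore, writing $z=z_\theta$ and $\xi=\xi_\theta$,
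$$\mathbf E_0\big(1+|z|+z\ln(1+z)\big)\mathbf 1_{\{|z|>\kappa\}}\le C_\kappa\mathbf E_0g(z)=o(\varphi^2).\tag{A.1}$$
Since $\mathbf E_0z=0$, the centring constant in $\xi$ is $o(\varphi^2)$. This proves the first two assertions.

Next,
$$KL(P_\theta,\tilde P_\theta)=\mathbf E_0\Big[(1+z)\ln\frac{1+z}{1+\xi}-(z-\xi)\Big].$$
On $\{|z|\le\kappa\}$ the integrand is at most $2(z-\xi)^2=o(\varphi^4)$. On the complement it is controlled by (A.1).

Put $v_\theta=2(\sqrt{1+z_\theta}-1)$. Then $\mathbf E_0(v_\theta-v_{\theta'})^2=4H^2(P_\theta,P_{\theta'})$ and $v_{\theta_0}=0$. By polarization,
$$\mathbf E_0v_\theta v_{\theta'}=\langle\theta-\theta_0,\theta'-\theta_0\rangle+o(\varphi^2).$$
On $\{|z|\le\kappa\}$ we have $|z-v_\theta|=v_\theta^2/4\le\kappa|v_\theta|/2$. Everywhere we have $v_\theta^2\le z\ln(1+z)$. So the $L_2(P_{\theta_0})$-norm of $\xi_\theta-v_\theta$ is at most $(\kappa/2+o(1))\varphi$, and the covariance bound follows.

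Finally, $\int(d\tilde P_\theta)^2/dP_\theta-1=\mathbf E_0(\xi-z)^2/(1+z)$. The set $\{|z|\le\kappa\}$ contributes $o(\varphi^4)$. On its complement the integrand is at most $(1+z)+3(1+z)^{-1}$. For a Gaussian step, $\ln(1+z)$ is normal with mean and variance $O(\varphi^2)$, so this part is $O(e^{-c/\varphi^2})$. ∎

### A.2 Proof of Lemma 4.1

Put $f=(\theta-\vartheta)/\psi$ and $D=D_T$. Then $|f|_u\le M$ and $|f-\Pi f|_q\le\eta$.

(a) Averaging over the cubes is a contraction in $L_q$ that fixes $\Pi f$. So replacing $a$ by its averages increases the loss by at most $2\eta$.

If $q=u=2$, project the result onto the $L_2$-ball of radius $M$. Then round it to an $\eta$-net of the piecewise constant functions in this ball.

If $u>q$, choose $B=B(M,\eta)$ such that $|(|f|-B)_+|_q\le\eta$. Project each value onto the ball of radius $B$ in $\mathbb R^m$, and round it to an $\eta$-net of that ball.

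In both cases $\ln|A|=O(D)$, and the total increase of the loss is at most $4\eta$.

(b) Applying $\Pi$ to the data, we observe $Y=\Pi f+\zeta$. Here $\zeta$ is a centred Gaussian piecewise constant function with a known law. By A₂), its covariance operator in $L_2$ has norm at most $C/D$. So a functional of $\zeta$ with a bounded Lipschitz constant in $L_2$ deviates from its mean by a fixed amount with probability at most $2e^{-cD}$.

Let $q=u=2$. The variable $|Y-a|_2$ concentrates at the bounded value $(|\Pi f-a|_2^2+\mathbf E|\zeta|_2^2)^{1/2}$. Hence $(|Y-a|_2^2-\mathbf E|\zeta|_2^2)_+^{1/2}$ is the required statistic.

Let $u>q$. The value of $\zeta$ on each cube has covariance at most $vI_m$, for a constant $v$. Add independent noise on each cube to make this covariance exactly $vI_m$. The covariance operator remains $O(1/D)$.

Put $w(x)=\min(|x|,2B)^q$. The function $w-(2B)^q$ is a uniform limit of functions with smooth, compactly supported Fourier transforms. Dividing such a transform by the Gaussian one, we find a bounded Lipschitz function $g$ with
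$$\sup_x|(g*\mathcal N(0,vI_m))(x)-w(x)|\le\eta^q/2 .$$
Then $\int_Kg(Y-a)$ is within $\eta^q$ of $\int_Kw(\Pi f-a)$, except with probability $2e^{-cD}$. The $q$-th root of the last integral is within $2\eta$ of $\ell(\theta,a)$. So the statistic $(\int_Kg(Y-a))_+^{1/q}$ has the required accuracy. ∎

### A.3 The Gaussian constant

We use a classical fact [22]. The norm closure $\mathfrak A$ of the classical pseudodifferential operators of order zero on the torus is a $C^*$-algebra. The principal symbol extends to a homomorphism of $\mathfrak A$ onto the continuous functions of $(x,\omega)$, and its kernel consists of the compact operators.

Let $e_k=e^{2\pi ik\cdot x}$. If $B\in\mathfrak A$ has symbol $\sigma$, then by approximation
$$|Be_k-\sigma(\cdot,k/|k|)e_k|_2\to0\qquad\text{as }|k|\to\infty .$$

Write $d'=d+2\beta$ and $\mathcal J=(1-\Delta)^{\beta/2}$. In both models
$$\|h\|_\vartheta^2=\langle F\mathcal J^{-1}h,\mathcal J^{-1}h\rangle_{L_2},$$
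where $F$ is a positive invertible operator acting on each of the $m$ components.

In Model II, Appendix A.5 shows that $F\in\mathfrak A$, with symbol $2\omega^\top I_\vartheta(x)\omega/\vartheta(x)^2$. Hence $F^{-1/2}\in\mathfrak A$. In Model I, $F$ is multiplication by $\mu_\vartheta$.

In either case $\theta_k$ has an unbiased Gaussian estimator of variance $v_k/T$, where
$$v_k=m(1+4\pi^2|k|^2)^\beta|F^{-1/2}e_k|_2^2,\qquad\sum_{|k|\le W}v_k\sim\Lambda(\vartheta)W^{d'} .$$

**Lemma A.1.** *Let $\Theta=W_r^s$, $q=2$ and $r_0=r-|\vartheta|^2_{(s)}$. Then*
$$\lim_{\delta\to0}\limsup_{T\to\infty}T^{\frac{2s}{2s+d'}}\rho_T(\vartheta,\delta)\le\gamma(r_0,\vartheta).$$
*If $\vartheta$ is interior, then $\liminf_TT^{2s/(2s+d')}\rho_T(\vartheta,\delta)\ge\gamma(r_0,\vartheta)$ for every $\delta>0$.*

**Proof.** We follow Pinsker's argument. For $r_1>0$ define $W$ by
$$W^{2s+d'}=\frac{r_1T(s+d')(2s+d')}{(2\pi)^{2s}\,s\,d'\,\Lambda(\vartheta)} .$$

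*Upper bound.* Let $r_1>r_0$. For large $k_0$ and small $\delta$, every $\theta\in\Theta(\vartheta,\delta)$ satisfies $\sum_{|k|>k_0}(2\pi|k|)^{2s}|\theta_k|^2\le r_1$. Use the weights $1$ for $|k|\le k_0$ and $(1-(|k|/W)^s)_+$ otherwise. The risk is at most
$$\frac{r_1}{(2\pi W)^{2s}}+\frac{\Lambda(\vartheta) W^{d'}}T\,\frac{2s^2+o(1)}{(s+d')(2s+d')}\sim\gamma(r_1,\vartheta)T^{-\frac{2s}{2s+d'}} .$$

*Lower bound.* Let $r_1<r_0$ and $\varepsilon>0$. Choose a real classical operator $B$ of order zero such that
$$|F^{1/2}Bg|_2\le|g|_2\ \text{ for all }g,\qquad\big||Be_k|_2-|F^{-1/2}e_k|_2\big|\le\varepsilon\ \text{ for all }k .$$
In Model II, take a slightly contracted norm approximation of $F^{-1/2}$. In Model I, take multiplication by a smooth periodic function that lies between $0$ and $\mu_\vartheta^{-1/2}$ and is close to the latter in $L_2$.

Let $g$ be a real centred stationary Gaussian field with $m$ independent components. Give it the Fourier variances $T^{-1}((W/|k|)^s-1)$ for $\varepsilon W\le|k|\le W$, and zero otherwise. Use the prior $\theta=\vartheta+h$ with $h=\mathcal JBg$.

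Since $\|h\|_\vartheta\le|g|_2$, observing $g$ in white noise of variance $1/T$ is more informative than the given experiment. So the Bayes risk is at least
$$\frac mT\sum_{\varepsilon W\le|k|\le W}|\mathcal JBe_k|_2^2\big(1-(|k|/W)^s\big)=(\gamma(r_1,\vartheta)+o(1))T^{-\frac{2s}{2s+d'}},$$
as $T\to\infty$ and then $\varepsilon\to0$. In the same way $\mathbf E|h|^2_{(s)}=r_1+o(1)$.

It remains to show that the prior concentrates on $\Theta(\vartheta,\delta)$. For the seminorm $|\cdot|_{(s)}$, the covariance operator of $h$ is $O(W^{-d})$. So for small $\varepsilon$, Gaussian concentration gives $|\vartheta+h|_{(s)}^2\le r$ except with probability $e^{-cW^d}$.

Pointwise, $h$ and $\nabla h/W$ have variances $O(\psi_T^2)$. Apply the inequality $|h|_\infty\le C|h|_j^{1-d/j}(|h|_j+|\nabla h|_j)^{d/j}$ with large $j$. It shows that, for any $c>0$, the probability $\mathbf P(|h|_\infty>c)$ decays faster than every power of $T$. The same is therefore true of the prior mass outside $\Theta(\vartheta,\delta)$. Estimators may be taken with values in $O$, so this mass contributes negligibly to the Bayes risk.

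In both parts, let $r_1\to r_0$. ∎

### A.4 Conditions A₁)–A₃) for Model I

All constants in this subsection are uniform over $|\theta|\le L$.

*Ergodic estimates.* The two-sided Gaussian bounds of [15] hold for measurable drifts with $|S(x)-S(x')|\le C(1\vee|x-x'|)$. They give $p_t(x,y)\le C(1\wedge t)^{-d/2}$, and $p_t(x,y)\ge c$ for $1\le t\le2$ and bounded $x,y$.

The function $1+|x|^2$ is a Lyapunov function. Let $T_K$ be the hitting time of $K$. The theorems on geometric ergodicity in [16, Chapters 15–16] yield, for $t\ge1$,
$$e^{ct}\sup_y|p_t(x,y)-\mu_\theta(y)|+\mathbf E_x|y_t|^2+\mathbf E_xe^{cT_K}\le C(1+|x|^2).\tag{A.2}$$
Also $c\le\mu_\theta\le C$ on $K$.

Let $0\le f\le C$ be supported in $K$, and put $\mathcal A_t=\int_0^tf(y_s)\,ds$. For $x\in K$ and $t\ge1$,
$$\mathbf E_x\mathcal A_t=t\int f\mu_\theta+O\Big(\chi\big({\textstyle\int}f\big)\Big),\qquad\mathbf E_x\mathcal A_t^j\le j!\,\big(\sup_{x'\in K}\mathbf E_{x'}\mathcal A_t\big)^j.\tag{A.3}$$
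Here $\chi(v)=v+\int_0^1\min(1,vs^{-d/2})\,ds$ tends to zero with $v$. The second inequality is Kac's moment bound, and it holds for any starting point.

For any $F\in L_2$ supported in $K$ we also have
$$\mathbf E_x\Big(\frac1t\int_1^{1+t}F(y_s)\,ds-\int F\mu_\theta\Big)^2\le\frac{C(1+|x|^2)|F|_2^2}t .\tag{A.4}$$
To prove this, use the Cauchy–Schwarz inequality for time lags below one, and (A.2) for larger lags.

*Continuity of the norms.* Since $\Delta\mu_\theta=2\operatorname{div}(S\mu_\theta)$ and $S\mu_\theta$ is locally bounded, the densities are uniformly Hölder continuous on $K$. With $h=\theta-\theta'$, ergodicity, Girsanov's formula and (A.3) give
$$\int|\mu_\theta-\mu_{\theta'}|\le Ce^{-ct}+C\big(t|h|_2^2+\chi(|h|_2^2)\big)^{1/2},\qquad t\ge1.$$
Hence $\sup_K|\mu_\theta-\mu_{\theta'}|\to0$ uniformly as $|h|_2\to0$.

*Condition A₁).* Put
$$\tau=\chi(4M^2\varphi_T^2)^{1/2}/\varphi_T^2,\qquad\sigma_{k+1}=\inf\{t\ge\sigma_k:y_t\in K\}+\tau .$$
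Then $\tau\to\infty$ and $\tau\varphi_T^2\to0$. By (A.2), $\mathbf E\sigma_k\le k(\tau+C)$.

The waiting part of a block has the same conditional law under all $\theta$. For the rest of the block, take $f=|\theta-\theta'|^2\mathbf 1_K$. Girsanov's formula gives
$$J=\tfrac12(\mathbf E_\theta+\mathbf E_{\theta'})\mathcal A_\tau,\qquad4H^2=8\,\mathbf E_{(\theta+\theta')/2}\big(1-e^{-\mathcal A_\tau/8}\big).$$
By (A.3), both are $\tau\|\theta-\theta'\|_\vartheta^2+o(\tau\varphi_T^2)$.

*Condition A₂).* Let $P_N$ be the $L_2$-projection onto piecewise polynomials of degree at most $\lfloor s\rfloor$ on the grid of mesh $1/N$. The Besov bound gives $|\theta-P_N\theta|_u\le CN^{-s}$.

Take for $N$ a large multiple of $\lceil D_T^{1/d}\rceil$, so that $|h-P_Nh|_u\le\eta\psi_T/3$ on $\Theta-\Theta$. Let $\Pi$ be averaging on the grid of mesh $1/(jN)$. For $[h]\le M$ we have $|P_Nh-\Pi P_Nh|_u\le CM\psi_T/j$. A large fixed $j$ gives A₂).

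*Condition A₃).* Take $N=\lceil D_T^{1/d}\rceil$. In the Gaussian model, apply $P_N$ to the data.

In the diffusion we use least squares on each cube $Q$ of the grid. Note that $T|Q|\asymp\varphi_T^{-2}$. Let $v$ be the vector of monomials rescaled to $Q$ and extended by zero, and put $\Gamma=\int_0^{\varepsilon T}vv^\top(y_t)\,dt$. If $\Gamma\ge cT|Q|\,I$, estimate the polynomial coefficients by
$$\Gamma^{-1}\int_0^{\varepsilon T}v(y_t)\,(dy_t-S_0(y_t)\,dt)^\top .$$
Otherwise estimate them by zero.

For small $c$, the second case has probability smaller than every power of $1/T$. To see this, use the blocks above with $\tau=2$. By (A.2), the first $\lfloor c_1T\rfloor$ blocks end before time $\varepsilon T$, except with exponentially small probability.

For a unit vector $e$, each block contributes to $e^\top\Gamma e$ a bounded nonnegative amount, with conditional mean at least $c_2|Q|$. The exponential Markov inequality bounds the lower tail of the sum by $e^{-c_3T|Q|}$. A net of unit vectors with mesh a small multiple of $|Q|$ has polynomial size, and the claim follows.

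Now (A.3) and the Burkholder inequality give, for every $j\ge2$,
$$\Big(\mathbf E_\theta\sup_Q|\theta^*-P_N\theta|^j\Big)^{1/j}\le C\Big(\frac1{|Q|}\int_Q|\theta-P_N\theta|+\varphi_T\Big).$$
Summing over the cubes with Minkowski's inequality bounds all moments of $|\theta^*-\theta|_u/\varphi_T$. ∎

### A.5 Conditions A₁)–A₃) for Model II

The set $\Theta$ is compact in $C^3$, so its $H^{-1}$ and $C^3$ topologies coincide. Put $\mathcal L_\theta=-\operatorname{div}(\theta\nabla\cdot)$, and let $p_{\theta,t}$ be its symmetric heat kernel.

We use standard parabolic regularity. One has $c\le p_\theta\le C$. For $t$ in compact subsets of $(0,\infty)$, the functions $p_{\theta,t}(\cdot,y)$ and $\partial_tp_{\theta,t}(\cdot,y)$ depend continuously on $(\theta,t,y)$ in $C^2$.

*Linearization.* The Duhamel identity below, the upper bound in $H^{-1}$ and the idea of testing against eigenfunctions follow [18]; see also [1].

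Put $B_hf=\operatorname{div}(h\nabla f)$, so that $\|B_hf\|_{H^{-2}}\le C\|h\|\,\|f\|_{C^2}$. Then $p_\theta-p_{\theta'}=\mathcal D_{\theta,\theta'}(\theta-\theta')$, where $\mathcal D_{\theta,\theta'}h$ is the kernel of
$$\int_0^1e^{-t\mathcal L_\theta}B_h\,e^{-(1-t)\mathcal L_{\theta'}}\,dt .$$
Fix $y$. Put $\mathcal L=1+\mathcal L_\theta$ and $G(t)=e^tB_hp_{\theta',1-t}(\cdot,y)$. After integration by parts, the integral over $[0,1/2]$ becomes
$$\mathcal L^{-1}G(0)-e^{-\mathcal L/2}\mathcal L^{-1}G(\tfrac12)+\int_0^{1/2}e^{-t\mathcal L}\mathcal L^{-1}G'(t)\,dt .\tag{A.5}$$
The integral over $[1/2,1]$ has the same form, with $(x,\theta)$ and $(y,\theta')$ exchanged.

The operators $\mathcal L^{-1}:H^{-2}\to L_2$ and $e^{-t\mathcal L}:L_2\to L_2$ are norm continuous in $\theta$. The second one is compact for $t>0$. Hence $\mathcal D_{\theta,\theta'}:H^{-1}\to L_2(K^2)$ is bounded and norm continuous in $(\theta,\theta')$, and $\dot p_\theta=\mathcal D_{\theta,\theta}$.

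This operator is also bounded below. Let $\mathcal L_{\theta'}e=\lambda e$ with $|e|_2=1$. The kernel $\mathcal D_{\theta,\theta'}h$ maps $e$ to $m_\lambda(\mathcal L_\theta)B_he$, where
$$m_\lambda(z)=\int_0^1e^{-tz-(1-t)\lambda}\,dt\ge\frac{e^{-\lambda}}{1+z}.$$
So $\|B_he\|_{H^{-2}}\le Ce^\lambda|\mathcal D_{\theta,\theta'}h|_2$.

For $f=e^{\pm2\pi ix_j}$ we have $\bar fB_hf=\pm2\pi i\,\partial_jh-4\pi^2h$. Summing over these $2d$ functions gives $\|h\|\le C\sum_f\|B_hf\|_{H^{-2}}$.

Each such $f$ is a $C^2$-limit of finite combinations of eigenfunctions. Indeed, $e^{-t\mathcal L_{\theta'}}f\to f$ in $C^2$, and $e^{-t\mathcal L_{\theta'}}$ is bounded from $L_2$ to $C^2$. Replace each $f$ by a close approximation and absorb the error. We get $\|h\|\le C|\mathcal D_{\theta,\theta'}h|_2$, with a constant that is uniform by compactness.

Thus the Fisher norms have the required properties. Moreover, as $\theta,\theta'\to\vartheta$, uniformly,
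$$\iint\frac{(p_\theta-p_{\theta'})^2}{p_\vartheta}=(1+o(1))\|\theta-\theta'\|_\vartheta^2 .\tag{A.6}$$

*The symbol.* The last two terms of (A.5) are compact operators of $h\in H^{-1}$. The operator $\mathcal L^{-1}-\theta^{-1}(1-\Delta)^{-1}$ maps $H^{-2}$ into $H^1$. The commutator of $\partial_j(1-\Delta)^{-1}$ with a $C^1$ function is compact from $H^{-1}$ to $L_2$. Therefore, with $U=\nabla(1-\Delta)^{-1}h$ and up to a compact operator,
$$\dot p_\theta h(x,y)=\frac{U(x)\cdot\nabla_xp_\theta}{\theta(x)}+\frac{U(y)\cdot\nabla_yp_\theta}{\theta(y)} .$$
In $\|h\|_\theta^2$, the cross term is given by an integral operator with a bounded kernel, so it is compact. Hence, up to a compact form,
$$\|h\|^2_\theta=2\int_K\frac{U^\top I_\theta U}{\theta^2}\,dx .$$
This gives $F\in\mathfrak A$, with the symbol stated in Appendix A.3.

*Condition A₁).* Let $\zeta_T\to0$ bound $|p_\theta/p_\vartheta-1|$ whenever $[\theta-\vartheta]\le M$. Put $\tau=\lceil(\zeta_T+\varphi_T)/\varphi_T^2\rceil$ and $\sigma_k=k\tau$. Let
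$$f(x)=\int\frac{(p_\theta-p_{\theta'})^2}{p_\vartheta}\,dy\le C\zeta_T^2 .$$
For one step from $x$ we have $KL=(1+o(1))f(x)/2$ and $H^2=(1+o(1))f(x)/4$, uniformly.

Consider any chain whose transition density is uniformly $(1+o(1))p_\vartheta$. Its $i$-step densities are bounded. They approach $1$ uniformly as $i,T\to\infty$, as one sees by comparing a fixed large number of last steps with those of $p_\vartheta$. Hence
$$\mathbf E_x\sum_{i<\tau}f(y_i)=\tau\int f+o(\tau\varphi_T^2).$$
By Kac's bound, the second moment of this sum is $O((\tau\varphi_T^2)^2)$.

The chain rule and (A.6) now give the assertion for $J$. The Hellinger affinity of a block equals
$$\mathbf E_x\prod_{i<\tau}\big(1-(1+o(1))f(y_i)/8\big),$$
computed for the chain with density proportional to $\sqrt{p_\theta p_{\theta'}}$. This gives the assertion for $4H^2$.

*Condition A₂).* Put $N=\lceil D_T^{1/d}\rceil$, so that $\psi_T\asymp N^{-s}$ and $\psi_T/\varphi_T\asymp N$. Let $\Pi$ be Fourier truncation at $|k|\le jN$, followed by averaging on the grid of mesh $1/(j^2N)$. Then $|\Pi h|_2\le CjN\|h\|$. For $h\in\Theta-\Theta$ with $[h]\le M$,
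$$|h-\Pi h|_2\le C(j^{-s}+M/j)\psi_T .$$

*Condition A₃).* In the Gaussian model, use Fourier truncation at $N$.

In the chain, maximize the likelihood of $y_1,\dots,y_{\lfloor\varepsilon T\rfloor}$, given $y_1$, over a $\varphi_T$-net of $\Theta$ in $H^{-1}$. The net can be chosen with $e^{O(D_T)}$ points.

Let $\theta_1$ be a net point within $\varphi_T$ of $\theta$, and let $\theta_2$ be one at distance $x\ge C\varphi_T$. We have shown that $|p_\theta-p_{\theta'}|_2\asymp\|\theta-\theta'\|$. So the bounded function $\ln(p_{\theta_2}/p_{\theta_1})$ has stationary mean at most $-cx^2$ and variance at most $Cx^2$.

We apply Bernstein's inequality for uniformly ergodic chains [20] to the pairs $(y_i,y_{i+1})$. For a bounded function with stationary variance $v$, it bounds the probability of a deviation $t$ of a sum of $n$ terms by $C\exp(-ct^2/(nv+t))$. The nonstationary start costs only a constant factor, since $y_1$ has a bounded density. A union bound gives
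$$\mathbf P_\theta(\|\theta^*-\theta\|>x)\le Ce^{CD_T-c\varepsilon Tx^2},\qquad x\ge C\varphi_T .$$
Finally, $|h|_2\le CN\|h\|+CN^{-s}$ on $\Theta-\Theta$. So all moments of $[\theta^*-\theta]$ are bounded. This completes the proof of Theorem 2.4. ∎

## References

1. G. S. Alberti, D. Barnes, A. Jambhale, R. Nickl. On low frequency inference for diffusions without the hot spots conjecture. arXiv:2410.19393.
2. C. Borell. Positivity improving operators and hypercontractivity. *Math. Z.* 180 (1982).
3. L. D. Brown, M. G. Low. Asymptotic equivalence of nonparametric regression and white noise. *Ann. Statist.* 24 (1996).
4. L. D. Brown, C.-H. Zhang. Asymptotic nonequivalence of nonparametric experiments when the smoothness index is 1/2. *Ann. Statist.* 26 (1998).
5. S. Chatterjee. A simple invariance theorem. arXiv:math/0508213.
6. A. Dalalyan. Sharp adaptive estimation of the drift function for ergodic diffusions. *Ann. Statist.* 33 (2005).
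7. A. Dalalyan, Yu. Kutoyants. Asymptotically efficient trend coefficient estimation for ergodic diffusion. *Math. Methods Statist.* 11 (2002).
8. A. Dalalyan, M. Reiß. Asymptotic statistical equivalence for ergodic diffusions: the multidimensional case. *Probab. Theory Related Fields* 137 (2007).
9. L. Galtchouk, S. Pergamenshchikov. Adaptive sequential estimation for ergodic diffusion processes in quadratic metric. Part 2: Asymptotic efficiency. arXiv:0804.1715.
10. E. Gobet, M. Hoffmann, M. Reiß. Nonparametric estimation of scalar diffusions based on low frequency data. *Ann. Statist.* 32 (2004).
11. G. K. Golubev. Local asymptotic normality in problems of nonparametric estimation of functions, and lower bounds for quadratic risks. *Theory Probab. Appl.* 36 (1991).
12. F. Krzakala, J. Xu, L. Zdeborová. Mutual information in rank-one matrix estimation. *IEEE Information Theory Workshop* (2016).
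13. O. Lepski, A. Nemirovski, V. Spokoiny. On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* 113 (1999).
14. J. Liu, R. van Handel, S. Verdú. Second-order converses via reverse hypercontractivity. arXiv:1812.10129.
15. S. Menozzi, A. Pesce, X. Zhang. Density and gradient estimates for non degenerate Brownian SDEs with unbounded measurable drift. *J. Differential Equations* 272 (2021).
16. S. Meyn, R. Tweedie. *Markov Chains and Stochastic Stability.* 2nd ed., Cambridge University Press, 2009.
17. A. Nagda, A. S. Wein. From weak to strong testing in Gaussian models. arXiv:2609.36050.
18. R. Nickl. Consistent inference for diffusions from low frequency measurements. *Ann. Statist.* 52 (2024).
19. M. Nussbaum. Asymptotic equivalence of density estimation and Gaussian white noise. *Ann. Statist.* 24 (1996).
20. D. Paulin. Concentration inequalities for Markov chains by Marton couplings and spectral methods. *Electron. J. Probab.* 20 (2015).
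21. M. S. Pinsker. Optimal filtering of square-integrable signals in Gaussian noise. *Probl. Inf. Transm.* 16 (1980).
22. R. T. Seeley. Integro-differential operators on vector bundles. *Trans. Amer. Math. Soc.* 117 (1965).
23. C. Strauch. Sharp adaptive drift estimation for ergodic diffusions: the multivariate case. *Stochastic Process. Appl.* 125 (2015).
24. W. Zou, G. Reeves. Gaussian comparison theorems for high-dimensional posterior inference. arXiv:2609.15791.
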